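\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Spectral rigidity of Liouville tori]{Global rigidity of analytic Liouville tori from periodic and antiperiodic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ and $g_0$ be real-analytic Riemannian metrics on the two-torus. Each has one periodic and three antiperiodic Laplace spectra. We prove the following, with no further assumption on $g$:
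\begin{enumerate}
\item if the four spectra of $g$ and $g_0$ agree and $g_0$ is a Liouville metric, then $g$ is a Liouville metric;
\item if $g_0$ is a metric of revolution, then two of the four spectra already force $g$ to be a metric of revolution;
\item for an explicit dense class of Liouville metrics $g_0$ on rectangular tori, equality of the four spectra forces $g$ to be isometric to $g_0$.
\end{enumerate}
This gives a global form, for analytic metrics and four spectra, of a local conjecture that Henheik, Kaloshin, Li and Vig stated for the periodic spectrum alone.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $g$ be a real-analytic metric on the two-torus. By uniformization we may write
\begin{equation}\label{conf}
g=\rho(x)\,(dx_1^2+dx_2^2)\quad\text{on }\R^2/\Gamma,
\end{equation}
where $\Gamma$ is a lattice and $\rho>0$ is analytic and $\Gamma$-periodic. Let $\Delta=-\rho^{-1}(\partial_1^2+\partial_2^2)$. Given a character $\chi:\Gamma\to\{\pm1\}$, consider the problem
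\begin{equation}\label{bc}
\Delta u=\lambda u,\qquad u(x+\gamma)=\chi(\gamma)u(x)\quad(\gamma\in\Gamma),
\end{equation}
and denote by $\Spec_\chi(g)$ its eigenvalues, with multiplicities. The trivial character gives the usual Laplace spectrum $\Spec(g)$, which we also call the \emph{periodic spectrum}. The other three characters give the \emph{antiperiodic spectra}.

\begin{definition}
Two metrics \emph{have the same four spectra} if their periodic spectra are equal and their three antiperiodic spectra are equal in some order.
\end{definition}

Equivalently, the two tori are isospectral, and so are their three connected double covers, in some order.

\begin{definition}
The metric \eqref{conf} is \emph{Liouville} if $\rho=f(x_1)+h(x_2)$ in some orthonormal coordinates on $\R^2$. It is a \emph{metric of revolution} if $h$ can be taken constant.
\end{definition}

These are exactly the metrics on the torus whose geodesic flow has a quadratic first integral independent of the energy \cite{BF}. We are concerned with two questions.
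\begin{enumerate}
\item[Q1.] Can one hear that a metric is Liouville?
\item[Q2.] Is a Liouville metric determined, among all metrics, by its spectral data?
\end{enumerate}
They are counterparts, for closed surfaces, of the problem of hearing an ellipse \cite{HZ}. Henheik, Kaloshin, Li and Vig conjectured that a metric which is sufficiently close to a Liouville metric, and has the same periodic spectrum, is isometric to it \cite[Conjecture 1.3]{HKLV}. The known results concern special deformations of generic Liouville metrics; see Remark \ref{known}.

We treat both questions globally in the analytic category, taking the four spectra as data. The answer to Q1 is affirmative without exception.

\begin{theorem}\label{main1}
Let $g$ and $g_0$ be analytic metrics on the two-torus with the same four spectra. If $g_0$ is Liouville, then $g$ is Liouville.
\end{theorem}

For a non-flat metric of revolution $f(x_1)|dx|^2$, exactly one nontrivial character is trivial on the lattice vectors parallel to the $x_2$-axis. We call it the \emph{meridian character}.

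\begin{theorem}\label{main2}
Let $g_0$ be a non-flat analytic metric of revolution with meridian character $\chi_0$, and let $g$ be an analytic metric on the two-torus. Assume that $\Spec(g)=\Spec(g_0)$, and that $\Spec_\chi(g)=\Spec_{\chi_0}(g_0)$ for some nontrivial $\chi$. Then $g$ is a metric of revolution.
\end{theorem}

Our answer to Q2 is the following. The symbol $\av{\cdot}$ stands for the mean of a periodic function.

\begin{theorem}\label{main3}
Let $g_0=(f(x_1)+h(x_2))|dx|^2$ be an analytic metric on $\R^2/(\ell_1\Z\oplus\ell_2\Z)$. Assume that $f$ has only one global minimum point on $\R/\ell_1\Z$, that $h$ has only one on $\R/\ell_2\Z$, and that
\begin{equation}\label{notie}
\big\langle\sqrt{f+\min h}\,\big\rangle\neq\big\langle\sqrt{h+\min f}\,\big\rangle .
\end{equation}
Then every analytic metric on the two-torus with the same four spectra as $g_0$ is isometric to $g_0$.
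\end{theorem}

The pairs $(f,h)$ allowed here contain a subset of the analytic pairs that is open and dense in the $C^2$ topology. For deformations with a symmetry, the periodic spectrum suffices.

\begin{corollary}\label{coro}
Let $g_s$, $s\in[0,1]$, be analytic metrics on $\R^2/\Z^2$ that are invariant under translations by $\frac12\Z^2$ and depend continuously on $s$ in the $C^0$ topology. Assume that $\Spec(g_s)$ does not depend on $s$. If $g_0$ is Liouville, then so is every $g_s$. If the quotient of $g_0$ by these translations satisfies the hypotheses of Theorem \ref{main3}, then every $g_s$ is isometric to $g_0$.
\end{corollary}

\begin{remark}
Theorems \ref{main1}--\ref{main3} do not require $g$ to be close to $g_0$, conformal to $g_0$, integrable or symmetric. No condition is placed on either length spectrum. On the other hand, we do not prove the conjecture of \cite{HKLV} as it is stated there: we use antiperiodic spectra in addition to the periodic one, and both metrics must be analytic.
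\end{remark}

\begin{remark}\label{known}
The closest earlier results are these.
\begin{enumerate}
\item[(a)] Henheik, Kaloshin, Li and Vig \cite{HKLV} proved that a generic smooth Liouville metric $\rho_0|dx|^2$ has no nontrivial isospectral deformation of the form $(\rho_0+\varepsilon U)|dx|^2$. For generic analytic $\rho_0$, they also proved that an isospectral conformal deformation stays Liouville, provided that it is analytic in $\varepsilon$ and its Taylor coefficients are trigonometric polynomials.
\item[(b)] Zelditch \cite{Z} proved that analytic simple spheres of revolution with simple length spectrum are spectrally determined within that class. Hezari and Zelditch \cite{HZ} proved that ellipses of small eccentricity are determined among all smooth domains.
\item[(c)] For Schr\"odinger operators on flat tori, separability of the potential is detected by spectral data. This is due to Eskin, Ralston and Trubowitz \cite{ERT} and Gordon and Kappeler \cite{GK} for periodic and Floquet spectra, and to B\"attig, Kn\"orrer and Trubowitz \cite{BKT} and Liu \cite{Liu} for a single Fermi variety.
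\item[(d)] Flatness of a two-torus is read off from the heat invariants \cite{MS}.
\end{enumerate}
\end{remark}

We now outline the proof. It does not rely on any classification of integrable geodesic flows; we pass instead from high energy to low energy.

The four spectra give the part of the wave trace that comes from a single coset of $2\Gamma$. For a Liouville metric, one such coset contains only homotopy classes whose shortest geodesics fill the torus. An induction on length shows that the same holds for $g$. It also splits the heat trace according to length. Here we use two known ideas: analytic continuation separates the terms of the wave trace \cite{ERT}, and shortest geodesics cannot cancel one another \cite{HZ,HKLV}. Accidental equalities between lengths are dealt with by counting rational points on the unit circle of the stable norm.

We then let the time in the heat trace tend to infinity. From the resulting expansion we isolate the second-order term of the dispersion relation on the complex cone $k_1^2+k_2^2=0$. The poles of this term carry the numbers $|\hat\rho(m)|^2$, and their positivity locates the frequencies of $\rho$. Second-order terms are used in this way to detect separable potentials in \cite{BKT} and \cite[Section 4]{Liu}.

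Section \ref{S2} fixes notation and states the results we quote. Section \ref{S3} is about shortest geodesics, and Section \ref{S4} derives the spectral invariants. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{S5}. Theorem \ref{main3} and Corollary \ref{coro} are proved in Section \ref{S6}.

\section{Basics}\label{S2}

We dilate the coordinates in \eqref{conf} so that $\av\rho=1$. The area $A$ of $g$ is then the covolume of $\Gamma$. Write
\[
\rho(x)=\sum_{m\in\Gamma^*}\hat\rho(m)e^{im\cdot x},\qquad \Gamma^*=\{m:\ m\cdot\Gamma\subset2\pi\Z\}.
\]
A \emph{frequency} of $\rho$ is an $m\neq0$ with $\hat\rho(m)\ne0$. Thus $g$ is Liouville if and only if all frequencies lie on two orthogonal lines through $0$. It is a metric of revolution if and only if they lie on one such line. We identify $\R^2$ with $\C$ and write $\theta_\gamma=\arg\gamma$. Objects attached to $g_0$ carry an index $0$.

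We lift $g$ to $\R^2$ and put, for $\gamma\in\Gamma\setminus\{0\}$,
\[
d_\gamma(x)=\dist_g(x,x+\gamma),\qquad L_\gamma=\min d_\gamma .
\]
Note that $L_\gamma\geq c|\gamma|$ for some $c>0$. We say that $\gamma$ is \emph{foliated} if $d_\gamma$ is constant.

Let $p_t(x,y)$ be the heat kernel of the lifted metric, and let $w(\tau,x,y)$ be the kernel of $\cos(\tau\sqrt\Delta)$. For $\gamma\in\Gamma$, define
\[
K_\gamma(t)=\int_{\R^2/\Gamma}p_t(x,x+\gamma)\rho\,dx,\qquad W_\gamma(\tau)=\int_{\R^2/\Gamma}w(\tau,x,x+\gamma)\rho\,dx .
\]
Each $W_\gamma$ is an even tempered distribution, and
\begin{equation}\label{transm}
K_\gamma(t)=(4\pi t)^{-1/2}\int_\R e^{-\tau^2/4t}\,W_\gamma(\tau)\,d\tau .
\end{equation}
The method of images gives
\begin{equation}\label{images}
\sum_{\lambda\in\Spec_\chi}e^{-t\lambda}=\sum_\gamma\chi(\gamma)K_\gamma(t),\qquad
\sum_{\lambda\in\Spec_\chi}\cos(\tau\sqrt\lambda)=\sum_\gamma\chi(\gamma)W_\gamma(\tau).
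\end{equation}

We use the following known facts.

\smallskip
{\bf (F1)} (Morse, Hedlund; see \cite[Section 6]{Ba}.) If $d_\gamma(x)=L_\gamma$, then a shortest segment from $x$ to $x+\gamma$ and its translates by $\Z\gamma$ form a geodesic that minimizes distance between any two of its points. We call it a \emph{$\gamma$-line}. Consequently $L_{n\gamma}=nL_\gamma$ for $n\geq1$, distinct $\gamma$-lines are disjoint, and $x+\gamma$ is not in the cut locus of $x$.

\smallskip
{\bf (F2)} (\cite{LY}; \cite{Mo,BA}.) For each $\varepsilon>0$ and $0<t\le1$,
\[
0<p_t(x,y)\le C_\varepsilon t^{-1}e^{-\dist_g(x,y)^2/(4+\varepsilon)t}.
\]
On the open set of pairs $(x,y)$ with $y$ outside the cut locus of $x$, one has
\[
p_t(x,y)=t^{-1}e^{-\dist_g(x,y)^2/4t}\,(b(x,y)+O(t))
\]
locally uniformly, with $b$ smooth and positive.

\smallskip
{\bf (F3)} For $\gamma\neq0$, the distribution $W_\gamma$ vanishes on $(-L_\gamma,L_\gamma)$. It is real analytic near $\tau>0$ unless some unit speed geodesic satisfies $\sigma(s+\tau)=\sigma(s)+\gamma$ for all $s$.

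The first assertion is finite propagation speed. The second is the analytic Poisson relation. Indeed, by propagation of analytic singularities \cite{Ho71,SKK}, the analytic wave front set of $w$ contains only covectors $(\tau,x,y;\omega,\xi,-\eta)$ with $|\omega|=|\xi|_g=|\eta|_g\neq0$ for which the geodesic flow takes $(y,\eta)$ to $(x,\xi)$ in time $\pm\tau$. Since $\omega\ne0$, one may restrict to $y=x+\gamma$, and integration over the torus retains only the covectors with $\xi=\eta$ \cite[Section 8.5]{Ho}.

\smallskip
{\bf (F4)} Parametric integrals of globally subanalytic functions are definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{CM,DM}. A definable subset of $\R^2$ that contains no semialgebraic arc has $O_\varepsilon(H^\varepsilon)$ rational points of height at most $H$ \cite{PW}. An absolutely irreducible projective plane curve of degree $D$ over $\Q$ has $O_\varepsilon(H^{2/D+\varepsilon})$ rational points of height at most $H$ \cite[Theorem 3]{HB}.

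\smallskip
We also need an elementary fact about moments.

\begin{lemma}\label{mom}
Let $\nu$ and $\nu_0$ be finite positive measures on $\C\setminus\{0\}$ whose supports are bounded and accumulate only at $0$. If $\int z^p\,d\nu=\int z^p\,d\nu_0$ for all $p\ge1$, then $\nu=\nu_0$.
\end{lemma}
\begin{proof}
The function $\zeta\mapsto\int z(1-\zeta z)^{-1}d\nu(z)$ is meromorphic on $\C$. Its Taylor coefficients at $0$ are the given moments, and its residue at $1/z$ is $-\nu(\{z\})$.
\end{proof}

\section{Technical preparations, I}\label{S3}

The first two lemmas hold for every analytic metric on the torus.

\begin{lemma}\label{fol}
If $\gamma$ is foliated, then $W_\gamma$ is real analytic on $(L_\gamma,\infty)$.
\end{lemma}
\begin{proof}
By (F1), exactly one $\gamma$-line passes through each point. A limit of $\gamma$-lines is a $\gamma$-line, so their unit tangents form a continuous vector field $X$. In the cylinder $\R^2/\Z\gamma$ the $\gamma$-lines become simple closed curves, and each of them separates the cylinder.

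Let $\sigma$ be a unit speed geodesic with $\sigma(s+\tau)=\sigma(s)+\gamma$, where $\tau>0$. If $\sigma$ is not a $\gamma$-line, then it is nowhere tangent to $X$, so $\det(\sigma',X)$ has constant sign. The closed curve that $\sigma$ defines in the cylinder then meets the $\gamma$-line through $\sigma(0)$ and always crosses it in the same direction. This is impossible for a separating curve. Hence $\sigma$ is a $\gamma$-line and $\tau=L_\gamma$. Now apply (F3).
\end{proof}

\begin{lemma}\label{small}
Let $\gamma\ne0$ and $\Theta_\gamma(t)=t\,e^{L_\gamma^2/4t}K_\gamma(t)$. As $t\to0^+$, the following hold.
\begin{enumerate}
\item If $\gamma$ is foliated, then $\Theta_\gamma(t)=a+O(t)$ for some constant $a$.
\item If $\gamma$ is not foliated, then $\Theta_\gamma(t)\to0$ and $\Theta_\gamma(t)\ge c\sqrt t$ for some $c>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z=\{d_\gamma=L_\gamma\}$ and $U=\{d_\gamma<L_\gamma+\varepsilon\}$, viewed as subsets of the torus. By (F1) we can choose $\varepsilon>0$ such that $x+\gamma$ is outside the cut locus of $x$ for all $x\in\overline U$. Then $d_\gamma$ is analytic on $U$, and (F2) gives
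\[
\Theta_\gamma(t)=\int_Ue^{-(d_\gamma^2-L_\gamma^2)/4t}\,\big(b(x,x+\gamma)+O(t)\big)\rho\,dx+O(e^{-c/t}).
\]
This proves (1).

Suppose that $Z$ has positive area. Then $d_\gamma=L_\gamma$ on a component $U'$ of $U$. Since $\overline{U'}\subset Z\subset U$, this component is closed, and so it is the whole torus. Therefore $Z$ is a null set in case (2), and $\Theta_\gamma\to0$ by dominated convergence. Finally, $Z$ contains a closed geodesic. Its $\sqrt t$-neighborhood has area at least $c\sqrt t$, and $d_\gamma^2-L_\gamma^2=O(t)$ there. This gives the lower bound.
\end{proof}

For the rest of this section, $\rho=f(x_1)+h(x_2)$ is analytic and not constant. If $\gamma\in\Gamma$, then $f(x_1+\gamma_1)-f(x_1)$ is constant, hence zero because $f$ is bounded. So $\gamma_1$ is a period of $f$, and likewise $\gamma_2$ is a period of $h$.

Put $\mu_-=-\min f$ and $\mu_+=\min h$. Then $\mu_-<\mu_+$. For $\mu\in[\mu_-,\mu_+]$ and $v\in\R^2$, define
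\begin{gather*}
c(\mu)=(c_1(\mu),c_2(\mu))=\Big(\big\langle\sqrt{f+\mu}\,\big\rangle,\big\langle\sqrt{h-\mu}\,\big\rangle\Big),\\
N(v)=\max_\mu\big(|v_1|c_1(\mu)+|v_2|c_2(\mu)\big).
\end{gather*}
The function $N$ is the stable norm of the metric; the curve $c$ also appears in \cite{HKLV}. For the standard basis vectors we have $N(e_1)=c_1(\mu_+)$ and $N(e_2)=c_2(\mu_-)$.

We call $\gamma\in\Gamma$ \emph{singular} if $\gamma_1=0$ and $f$ is not constant, or if $\gamma_2=0$ and $h$ is not constant.

\begin{lemma}\label{liou}
\begin{enumerate}
\item $N$ is analytic on the open first quadrant. There $\nabla N(v)=c(\mu(v))$, where $\mu(v)$ decreases from $\mu_+$ to $\mu_-$ as $\arg v$ increases from $0$ to $\pi/2$.
\item If $\gamma$ is not singular, then $\gamma$ is foliated and $L_\gamma=N(\gamma)$.
\item $|c(\mu)|^2$ is strictly concave.
\item Every minimum point of $N$ on the unit circle lies on a coordinate axis.
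\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $(\mu_-,\mu_+)$ the functions $c_1,c_2$ are analytic, with $c_1'>0>c_2'$ and $c_1'',c_2''<0$. Since $f-\min f$ vanishes at least to second order at a minimum point, $c_1'\to+\infty$ at $\mu_-$. Similarly $c_2'\to-\infty$ at $\mu_+$. Thus $-c_2'/c_1'$ increases from $0$ to $\infty$ and has positive derivative. For $v_1,v_2>0$, the maximum defining $N(v)$ is attained at the unique solution $\mu(v)$ of $-c_2'/c_1'=v_1/v_2$. This proves (1).

(2) By symmetry we may take $\gamma_1,\gamma_2\geq0$. The $C^1$ function
\[
u_\mu(x)=\int_0^{x_1}\sqrt{f+\mu}\,ds+\int_0^{x_2}\sqrt{h-\mu}\,ds
\]
satisfies $|du_\mu|_g=1$ and $u_\mu(x+\gamma)-u_\mu(x)=\gamma\cdot c(\mu)$. Hence $d_\gamma\ge N(\gamma)$.

If $\gamma_1,\gamma_2>0$, take $\mu=\mu(\gamma)$ and solve $\dot x_1=\sqrt{f+\mu}$, $\dot x_2=\sqrt{h-\mu}$ from any initial point $x$. The first coordinate advances by $\gamma_1$ in time $2\gamma_1c_1'(\mu)$. The second advances by $\gamma_2$ in time $-2\gamma_2c_2'(\mu)$. These times are equal, so the curve reaches $x+\gamma$. It is a gradient line of $u_\mu$, so its length is $\gamma\cdot c(\mu)=N(\gamma)$.

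If $\gamma_2=0$, then $h$ is constant, and the straight segment from $x$ to $x+\gamma$ has length $\gamma_1c_1(\mu_+)=N(\gamma)$. The case $\gamma_1=0$ is the same.

(3) The function $c_1^2$ is the mean, over $s$ and $s'$, of $\sqrt{(f(s)+\mu)(f(s')+\mu)}$. This expression is concave in $\mu$, and strictly so when $f(s)\ne f(s')$. The same applies to $c_2^2$, and $f,h$ are not both constant.

(4) Suppose that a minimum point $v$ lies in the open first quadrant. Then $\nabla N(v)=N(v)v$. By (1) and (3),
\[
N(v)=|c(\mu(v))|>\min\{|c(\mu_+)|,|c(\mu_-)|\}\ge\min\{N(e_1),N(e_2)\},
\]
which is a contradiction. The other quadrants follow by symmetry.
\end{proof}

The next lemma takes the place of a simplicity assumption on the length spectrum.

\begin{lemma}\label{primes}
Let $L>0$. For infinitely many primes $n$, every $\gamma\in\Gamma$ with $N(\gamma)=nL$ belongs to $n\Gamma$.
\end{lemma}
\begin{proof}
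Use a basis of $\Gamma$ to define rational points of $\R^2$. A prime $n\le H$ that violates the conclusion gives a rational point $\gamma/n$ on $\{N=L\}$, with exact denominator $n$ and height $O(H)$. Different primes give different points. By the prime number theorem, it suffices to show that $\{N=L\}$ has $O(H^{3/4})$ rational points of height at most $H$.

Let $Y$ be the part of $\{N=L\}$ in one of the four open quadrants. It is a connected analytic arc, and it is definable in $\R_{\rm an,exp}$ by (F4). If $Y$ contains no semialgebraic arc, then (F4) gives the bound. Otherwise, by analytic continuation, $Y$ lies on an absolutely irreducible real algebraic curve, of degree $D$ say. If this curve is not defined over $\Q$, it has finitely many rational points. If it is defined over $\Q$ and $D\geq3$, then (F4) again gives the bound. It remains to exclude $D\le2$. By symmetry we may work in the first quadrant.

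The tangent lines of $Y$ are $\{v\cdot c(\mu)=L\}$, $\mu_-<\mu<\mu_+$. They are distinct, so $D\neq1$. Suppose that $D=2$. The dual of a nonsingular conic is a conic, so $P(c_1,c_2)=0$ for a nonzero real polynomial $P=P_2+P_1+P_0$, where $P_j$ is homogeneous of degree $j$. The functions $c_1,c_2$ extend holomorphically to $\operatorname{Im}\mu>0$, and the relation persists there. For large $\mu=z^2$, with $z$ in the first quadrant,
\[
c_1=z\,\alpha(z^2),\qquad c_2=-iz\,\beta(z^2),
\]
where $\alpha$ and $\beta$ are holomorphic near $\infty$ and equal to $1$ at $\infty$. Thus
\[
z^2P_2(\alpha,-i\beta)+zP_1(\alpha,-i\beta)+P_0=0
\]
for all large $z$. Separating the even and odd parts and letting $z\to\infty$, we get $P_1(1,-i)=P_2(1,-i)=0$. As the coefficients are real, $P_1=0$ and $P_2$ is a multiple of $c_1^2+c_2^2$. This multiple is nonzero because $P\neq0$. So $|c(\mu)|^2$ is constant, contrary to Lemma \ref{liou}(3).
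\end{proof}

\section{Technical preparations, II}\label{S4}

We first compute $K_\gamma(t)$ for large $t$, for an arbitrary metric \eqref{conf}. For $k\in\R^2$, let $\Delta_k$ denote $\Delta$ with the boundary condition $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$, and let $E(k)$ be its lowest eigenvalue. Then $E(k)>0$ for $k\notin\Gamma^*$. Near $k=0$ this eigenvalue is simple, analytic and even. For complex $k$, the symbol $|k|^2$ means $k_1^2+k_2^2$. Regarding $m$ as a complex number, set
\begin{equation}\label{sp}
s_p=\sum_{m\ne0}\frac{|\hat\rho(m)|^2}{|m|^2\,m^{2p}},\qquad p\geq0 .
\end{equation}

\begin{lemma}\label{disp}
Near $k=0$ we have $E(k)=|k|^2-|k|^4B(k)$, where $B$ is analytic and even. Expand its powers in polar coordinates:
\[
B(k)^r=\sum_{d\ge0}\sum_{|q|\le d}B^{(r)}_{d,q}\,|k|^{2d}e^{2iq\arg k}.
\]
Then $B^{(1)}_{p,p}=s_p$ and $B^{(1)}_{p,-p}=\overline{s_p}$.
\end{lemma}
\begin{proof}
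Write the eigenfunction as $e^{ik\cdot x}(1+v)$, with $v$ periodic and $\av v=0$. Let $G_k$ be the Fourier multiplier whose symbol is $|k+m|^{-2}$ for $m\ne0$ and $0$ for $m=0$. The eigenvalue equation is equivalent to
\[
v=E\,G_k\rho(1+v),\qquad |k|^2=E\av{\rho(1+v)}.
\]
Eliminating $v$ gives $|k|^2=E+E^2F(k,E)$, where $F(k,E)=\av{\rho(1-EG_k\rho)^{-1}G_k\rho}$ is holomorphic near $0\in\C^3$. Hence $E=|k|^2/(1+EF)$, and $E=|k|^2-|k|^4B$ with $B=F/(1+EF)^2$.

On the cone $|k|^2=0$ we have $E=0$, and therefore
\[
B(k)=F(k,0)=\sum_{m\ne0}\frac{|\hat\rho(m)|^2}{|k+m|^2}.
\]
Use $\zeta=k_1+ik_2$ and $\zeta'=k_1-ik_2$ as coordinates, so that $|k+m|^2=(\zeta+m)(\zeta'+\bar m)$. The number $B^{(1)}_{p,p}$ is the coefficient of $\zeta^{2p}$ in
\[
B|_{\zeta'=0}=\sum_{m\neq0}\frac{|\hat\rho(m)|^2}{|m|^2(1+\zeta/m)},
\]
which is $s_p$. The last claim holds because $B$ is real for real $k$.
\end{proof}

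Put $\Pi_0=1$ and, for $w\geq1$,
\begin{equation}\label{Pi}
\Pi_w(j,\theta)=\sum_{r=1}^w\ \sum_{|q|\le w-r}\frac{B^{(r)}_{w-r,q}}{r!}\,e^{2iq\theta}\prod_{a=0}^{|q|-1}(j-a)\prod_{a=|q|+1}^{w+r}(j+a).
\end{equation}
This is a polynomial in $j$ and a trigonometric polynomial in $\theta$.

\begin{lemma}\label{large}
For fixed $\gamma\neq0$, as $t\to\infty$,
\begin{equation}\label{exp}
K_\gamma(t)\sim\frac A{4\pi t}\sum_{j,w\ge0}\frac1{j!}\Big(-\frac{|\gamma|^2}{4}\Big)^j\,\Pi_w(j,\theta_\gamma)\,t^{-j-w}.
\end{equation}
Moreover, for $p\geq1$,
\begin{equation}\label{top}
\Pi_{p+1}(-p,\theta)=4(-1)^p\,\frac{(2p-1)!}{(p-1)!}\,\operatorname{Re}\big(s_pe^{2ip\theta}\big).
\end{equation}
\end{lemma}
\begin{proof}
The $K_\gamma(t)$ are the Fourier coefficients of $k\mapsto\tr e^{-t\Delta_k}$. So for small $\varepsilon>0$,
\[
K_\gamma(t)=\frac A{4\pi^2}\int_{|k|<\varepsilon}\cos(k\cdot\gamma)\,e^{-t|k|^2}e^{t|k|^4B(k)}\,dk+O(e^{-ct}).
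\]
By Laplace's method, we may expand the cosine and the last exponential and integrate term by term over $\R^2$. We have
\[
\int_{\R^2}\frac{(k\cdot\gamma)^{2j}}{(2j)!}\,|k|^{4r+2d}e^{2iq\arg k}e^{-t|k|^2}dk
=\frac{\pi\,|\gamma|^{2j}e^{2iq\theta_\gamma}}{4^j\,t^{j+2r+d+1}}\cdot\frac{(j+2r+d)!}{(j-|q|)!\,(j+|q|)!},
\]
where the right side is $0$ if $j<|q|$. Multiply by $(-1)^jt^rB^{(r)}_{d,q}/r!$ and put $w=r+d$. This gives \eqref{exp}.

Now take $w=p+1$ and $j=-p$ in \eqref{Pi}. If $|q|\le p-1$, the last product contains the factor $j+p=0$. Only the terms with $r=1$ and $q=\pm p$ survive, and \eqref{top} follows from Lemma \ref{disp}.
\end{proof}

We turn to the comparison of two metrics.

\begin{definition}\label{match}
Let $g$ and $g_0$ be analytic metrics of equal area, with $g_0$ Liouville and not flat. Let $C\subset\Gamma$ and $C_0\subset\Gamma_0$ be nonempty unions of nonzero cosets of $2\Gamma$ and $2\Gamma_0$, respectively. We say that $C$ and $C_0$ are \emph{matched} if $C_0$ contains no singular vector and
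\begin{equation}\label{sums}
\sum_{\delta\in C}K_\delta=\sum_{\gamma\in C_0}K^0_\gamma,\qquad \sum_{\delta\in C}W_\delta=\sum_{\gamma\in C_0}W^0_\gamma .
\end{equation}
\end{definition}

From now on $N$ denotes the stable norm of $g_0$. For $L>0$, write
\[
C(L)=\{\delta\in C:\ L_\delta=L\},\qquad C_0(L)=\{\gamma\in C_0:\ N(\gamma)=L\}.
\]

\begin{theorem}\label{split}
Let $C$ and $C_0$ be matched. Then for every $L>0$ we have $\#C(L)=\#C_0(L)$ and
\begin{equation}\label{byL}
\sum_{\delta\in C(L)}K_\delta=\sum_{\gamma\in C_0(L)}K^0_\gamma .
\end{equation}
\end{theorem}
\begin{proof}
The values of $L$ for which $C(L)$ or $C_0(L)$ is nonempty form a sequence tending to infinity. We prove by induction along this sequence that
\[
\mathcal W_L:=\sum_{\delta\in C(L)}W_\delta-\sum_{\gamma\in C_0(L)}W^0_\gamma=0 .
\]
By \eqref{transm}, this implies \eqref{byL}.

Assume the claim for all values below $L$, and let $L'$ be the next value above $L$. In both identities \eqref{sums}, cancel the terms of length less than $L$. By (F2), the heat terms of length at least $L'$ have sum $O(e^{-(L^2+c)/4t})$ as $t\to0^+$, for some $c>0$. Therefore
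\[
\sum_{\delta\in C(L)}\Theta_\delta(t)=\sum_{\gamma\in C_0(L)}\Theta^0_\gamma(t)+O(t).
\]
All $\gamma\in C_0$ are foliated, by Lemma \ref{liou}(2). By Lemma \ref{small}(1), the sum of $\Theta_\delta$ over the non-foliated $\delta\in C(L)$ is then $a+O(t)$ for some constant $a$. By Lemma \ref{small}(2) this sum tends to $0$, so $a=0$. The same lemma shows that the sum is at least $c\sqrt t$ unless it is empty. Hence every $\delta\in C(L)$ is foliated.

By Lemma \ref{fol}, $\mathcal W_L$ is analytic on $(L,\infty)$. By \eqref{sums}, the induction hypothesis and (F3), it vanishes on $(-L',L')$. As it is even, it vanishes identically. This completes the induction.

The cardinalities agree by \eqref{byL} and the leading term of \eqref{exp}, since $A=A_0$.
\end{proof}

\begin{theorem}\label{shell}
Let $C$ and $C_0$ be matched, and let $\gamma^*\in C_0$. Put $L=N(\gamma^*)$ and
\[
S=\{\delta\in C(L):\ |\delta|=|\gamma^*|\},\qquad S_0=\{\gamma\in C_0(L):\ |\gamma|=|\gamma^*|\}.
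\]
\begin{enumerate}
\item For every $w\ge0$, the following polynomials in $j$ are equal:
\[
\sum_{\delta\in S}\Pi_w(j,\theta_\delta)=\sum_{\gamma\in S_0}\Pi^0_w(j,\theta_\gamma).
\]
In particular $\#S=\#S_0\geq1$.
\item The function $\rho$ is not constant. For every $\delta\in S$ and every frequency $m$ of $\rho$, there are $\gamma\in S_0$ and a frequency $m_0$ of $\rho_0$ such that
\begin{equation}\label{angle}
\arg m-\theta_\delta\equiv\pm(\arg m_0-\theta_\gamma)\pmod\pi .
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Let $n$ be an odd prime as in Lemma \ref{primes}, applied to $g_0$. Multiplication by $n$ fixes every coset of $2\Gamma_0$, so $C_0(nL)=nC_0(L)$. For $g$, (F1) gives $nC(L)\subset C(nL)$. By Theorem \ref{split},
\[
\#C(nL)=\#C_0(nL)=\#C_0(L)=\#C(L).
\]
Hence $C(nL)=nC(L)$. Now \eqref{byL} shows that, for infinitely many $n$,
\[
\sum_{\delta\in C(L)}K_{n\delta}=\sum_{\gamma\in C_0(L)}K^0_{n\gamma}.
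\]
Insert \eqref{exp}. The coefficient of each power of $t$ is a polynomial in $n$, so we may compare the coefficients of $n^{2j}$. For all integers $j,w\geq0$ this gives
\[
\sum_{\delta\in C(L)}|\delta|^{2j}\,\Pi_w(j,\theta_\delta)=\sum_{\gamma\in C_0(L)}|\gamma|^{2j}\,\Pi^0_w(j,\theta_\gamma).
\]
The sequences $j\mapsto j^aR^{2j}$, for distinct pairs $(a,R)$ with $a\in\Z_{\ge0}$ and $R>0$, are linearly independent. Taking the terms with $R=|\gamma^*|$ proves (1).

Since (1) is an identity of polynomials, we may put $w=p+1$ and $j=-p$ in it. By \eqref{top} and \eqref{sp}, for all $p\geq1$,
\begin{equation}\label{moments}
\sum_{\delta\in S}\sum_{m\ne0}\frac{|\hat\rho(m)|^2}{|m|^2}\operatorname{Re}\Big(\frac{e^{i\theta_\delta}}m\Big)^{2p}
=\sum_{\gamma\in S_0}\sum_{m_0\ne0}\frac{|\hat\rho_0(m_0)|^2}{|m_0|^2}\operatorname{Re}\Big(\frac{e^{i\theta_\gamma}}{m_0}\Big)^{2p}.
\end{equation}
Let $\nu$ be the positive measure obtained by placing, for each pair $(\delta,m)$, the mass $|\hat\rho(m)|^2/|m|^2$ at $(e^{i\theta_\delta}/m)^2$ and also at the conjugate point. Define $\nu_0$ in the same way. By \eqref{moments} and Lemma \ref{mom}, $\nu=\nu_0$. Since $\nu_0\neq0$, the function $\rho$ is not constant. Every atom of $\nu$ is an atom of $\nu_0$, and comparing arguments gives \eqref{angle}.
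\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{S5}

In both theorems $g$ and $g_0$ have the same area, by Weyl's law.

\begin{proof}[\bf Proof of Theorem \ref{main1}]
The coefficient of $t$ in the small time expansion of the heat trace is a positive multiple of the integral of the squared curvature \cite{MS}. So if $g_0$ is flat, then $g$ is flat. Assume that $g_0$ is not flat.

Each coordinate axis meets $\Gamma_0$ in a cyclic group, possibly trivial. Hence the singular vectors meet at most two of the three nonzero cosets of $2\Gamma_0$. Let $C_0$ be a nonzero coset that they miss.

By hypothesis, there is a bijection $\chi\mapsto\chi_0$ between the real characters of $\Gamma$ and those of $\Gamma_0$ that preserves the spectra and the trivial character. Any such bijection between two copies of $(\Z/2\Z)^2$ is a group isomorphism. So there is a nonzero coset $C$ of $2\Gamma$ with $\chi(C)=\chi_0(C_0)$ for all $\chi$. The indicator function of $C$ is $\frac14\sum_\chi\chi(C)\chi$, and similarly for $C_0$. By \eqref{images}, $C$ and $C_0$ are matched.

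Let $\varepsilon>0$, and let $N_*$ be the minimum of $N$ on the unit circle. By Lemma \ref{liou}(4) and compactness, there is $\eta>0$ such that
\[
v\neq0,\quad N(v)<(N_*+\eta)|v|\quad\Longrightarrow\quad\dist\big(\arg v,\tfrac\pi2\Z\big)<\varepsilon .
\]
The directions of the vectors in $C_0$ are dense. We can therefore choose $\gamma^*\in C_0$ with $N(\gamma^*)<(N_*+\eta)|\gamma^*|$. Apply Theorem \ref{shell} and fix $\delta\in S$.

All $\gamma\in S_0$ have the same ratio $N(\gamma)/|\gamma|$ as $\gamma^*$, so $\theta_\gamma$ is within $\varepsilon$ of $\frac\pi2\Z$. All frequencies of $\rho_0$ have argument in $\frac\pi2\Z$. By \eqref{angle}, $\arg m-\theta_\delta$ is within $\varepsilon$ of $\frac\pi2\Z$ for every frequency $m$ of $\rho$. Thus any two frequencies $m,m'$ of $\rho$ satisfy
\[
\dist\big(\arg m-\arg m',\tfrac\pi2\Z\big)<2\varepsilon .
\]
Since $\varepsilon$ is arbitrary, the frequencies of $\rho$ lie on two orthogonal lines. So $g$ is Liouville.
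\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Write $\rho_0=f(x_1)$, so that $h=0$. The singular vectors are those on the $x_2$-axis, and $\chi_0$ equals $1$ on them. Let $C=\{\chi=-1\}$ and $C_0=\{\chi_0=-1\}$. Their indicator functions are $\frac12(1-\chi)$ and $\frac12(1-\chi_0)$, so they are matched by \eqref{images}.

Here $N(e_2)=\sqrt{\min f}<\av{\sqrt f}=N(e_1)$. By Lemma \ref{liou}(4), the only minimum points of $N$ on the unit circle are $\pm e_2$. As in the preceding proof, choose $\gamma^*$ such that $\theta_\gamma$ is within $\varepsilon$ of $\frac\pi2+\pi\Z$ for all $\gamma\in S_0$, and fix $\delta\in S$. The frequencies of $\rho_0$ have argument in $\pi\Z$. By \eqref{angle}, $\arg m-\theta_\delta$ is within $\varepsilon$ of $\frac\pi2+\pi\Z$ for every frequency $m$ of $\rho$. Letting $\varepsilon\to0$, we see that the frequencies of $\rho$ lie on one line.
\end{proof}

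\section{Proof of Theorem \ref{main3} and Corollary \ref{coro}}\label{S6}

For a real function $f$ of period $\ell$, let $\Lambda_f(\lambda,\kappa)$ be the lowest eigenvalue of $(-i\frac d{ds}+\kappa)^2-\lambda f$ on $\R/\ell\Z$. It is analytic near $(0,0)$ and even in $\kappa$. If $\rho=f(x_1)+h(x_2)$, then separation of variables gives, for small $k$,
\begin{equation}\label{sep}
\Lambda_f(E(k),k_1)+\Lambda_h(E(k),k_2)=0 .
\end{equation}
This equation determines $E(k)$ near $0$, by the implicit function theorem. Hence, for a Liouville metric, $E$ is even in each variable separately, and $\Pi_w(j,\theta)$ is even and $\pi$-periodic in $\theta$.

\begin{proof}[\bf Proof of Theorem \ref{main3}]
The hypotheses are unchanged by the normalization $\av{\rho_0}=1$. Take $C$ and $C_0$ as in the proof of Theorem \ref{main1}. By that theorem, we may rotate the coordinates of $g$ so that $\rho=\tilde f(x_1)+\tilde h(x_2)$. By Theorem \ref{shell}(2), $\rho$ is not constant. Let $\tilde N$ be the stable norm of $g$, and put
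\[
\varphi(\theta)=N(e^{i\theta}),\qquad\tilde\varphi(\theta)=\tilde N(e^{i\theta}).
\]
Both functions are continuous, even and $\pi$-periodic, and they are analytic on $(0,\pi/2)$.

\smallskip
{\bf Step 1.} \emph{After possibly exchanging the coordinates of $g$, we have $E=E_0$ near $0$ and $\Gamma=\Gamma_0$.}

Condition \eqref{notie} says that $\varphi(0)\ne\varphi(\pi/2)$. We may assume that $\varphi(\pi/2)<\varphi(0)$. By Lemma \ref{liou}(4), $\pi/2$ is the only minimum point of $\varphi$ modulo $\pi$. By Lemma \ref{liou}(1), $\varphi'(\theta)\to-c_1(\mu_-)<0$ as $\theta\uparrow\pi/2$. Hence there is a compact interval $J\subset(0,\pi/2)$ of positive length such that
\[
\theta\in J,\quad\varphi(\theta')=\varphi(\theta)\quad\Longrightarrow\quad\theta'\equiv\pm\theta\pmod\pi .
\]
Infinitely many $\theta\in J$ are arguments of vectors in $C_0$. For each of them, choose such a vector $\gamma^*$ and apply Theorem \ref{shell}.

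All $\gamma\in S_0$ satisfy $\theta_\gamma\equiv\pm\theta$ modulo $\pi$. The frequencies of both metrics lie on the axes, so \eqref{angle} gives $\theta_\delta\equiv\pm\theta$ modulo $\pi/2$ for all $\delta\in S$. In particular $\delta$ is not singular, and Lemma \ref{liou}(2) gives $\tilde\varphi(\theta_\delta)=\varphi(\theta)$. Thus each $\delta\in S$ is of one of two types:
\begin{enumerate}
\item[(I)] $\theta_\delta\equiv\pm\theta\pmod\pi$, and $\tilde\varphi(\theta)=\varphi(\theta)$;
\item[(II)] $\theta_\delta\equiv\pm(\frac\pi2-\theta)\pmod\pi$, and $\tilde\varphi(\frac\pi2-\theta)=\varphi(\theta)$.
\end{enumerate}
Suppose that each type occurs for infinitely many $\theta\in J$. By analyticity, both identities then hold on $(0,\pi/2)$. This gives $\varphi(0)=\varphi(\pi/2)$, a contradiction. So, after exchanging the coordinates of $g$ if necessary, there are infinitely many $\theta\in J$ for which only type (I) occurs.

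For these $\theta$, Theorem \ref{shell}(1) reads $\Pi_w(j,\theta)=\Pi^0_w(j,\theta)$. Both sides are trigonometric polynomials, so they agree for all $\theta$. In \eqref{Pi}, the terms with $r\geq2$ involve only Taylor coefficients of $B$ of degree less than $2(w-1)$. The terms with $r=1$ determine the coefficients of degree $2(w-1)$. Induction on $w$ gives $B=B_0$, and so $E=E_0$ near $0$.

In particular $s_p=s_p^0$ for all $p$. Apply Lemma \ref{mom} to the masses $|\hat\rho(m)|^2/|m|^2$ placed at $m^{-2}$. It shows that $\rho$ and $\rho_0$ have the same frequencies. Since the minimum points are unique, $\ell_1$ and $\ell_2$ are the least periods of $f$ and $h$, and so the frequencies of $\rho_0$ generate $\Gamma_0^*$. Hence $\Gamma_0^*\subset\Gamma^*$. The covolumes are equal, so $\Gamma=\Gamma_0$.

\smallskip
{\bf Step 2.} \emph{After moving a constant from $\tilde f$ to $\tilde h$, we have $\Lambda_{\tilde f}=\Lambda_f$ and $\Lambda_{\tilde h}=\Lambda_h$ near $(0,0)$.}

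Choose the constant so that $\av{\tilde f}=\av f$. Then also $\av{\tilde h}=\av h$. Perturbation theory gives
\[
\Lambda_f(\lambda,\kappa)=\kappa^2-\lambda\av f+\sum_{n\ge2}\lambda^nR_{f,n}(\kappa^2).
\]
Each $R_{f,n}$ is a finite sum of products of matrix elements formed from $f$ and the reduced resolvent, and the reduced resolvent occurs in every product. The reduced resolvent is the Fourier multiplier with symbol $(a^2+2\kappa a)^{-1}$, $a\in\frac{2\pi}{\ell_1}\Z\setminus\{0\}$. Its norm is $O(1/|\operatorname{Im}\kappa|)$. Therefore $R_{f,n}(z)$ is holomorphic on $\C\setminus[\pi^2/\ell_1^2,\infty)$ and tends to $0$ as $z\to\infty$ in $\operatorname{Re}z\le0$. The same holds for $\tilde f$, and for $h$ and $\tilde h$ with $\ell_2$ in place of $\ell_1$.

Suppose that the claim fails. Let $n$ be the first index for which
\[
D_1=R_{\tilde f,n}-R_{f,n}\quad\text{and}\quad D_2=R_{\tilde h,n}-R_{h,n}
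\]
are not both zero. Subtract the identities \eqref{sep} for the two metrics, divide by $E(k)^n$, and restrict to the complex cone $k_1^2+k_2^2=0$, on which $E=0$. We obtain $D_1(z)=-D_2(-z)$ near $z=0$. The left side is holomorphic off a ray in $(0,\infty)$, and the right side is holomorphic off a ray in $(-\infty,0)$. So they define an entire function. It tends to $0$ at infinity in both half-planes, and hence it vanishes. Thus $D_1=D_2=0$, a contradiction.

\smallskip
{\bf Step 3.} \emph{We have $\tilde f(s)=f(\pm s+a)$ and $\tilde h(s)=h(\pm s+a')$, for some signs and some $a,a'\in\R$.}

The Hill discriminant of $-u''-\lambda fu=zu$ is entire in $(\lambda,z)$ and equals $2\cos\kappa\ell_1$ at $z=\Lambda_f(\lambda,\kappa)$. By Step 2, the discriminants for $f$ and $\tilde f$ agree on an open subset of $\R^2$, and hence everywhere. Take $\lambda=-\hbar^{-2}$. We find that $-\hbar^2\frac{d^2}{ds^2}+f$ and $-\hbar^2\frac{d^2}{ds^2}+\tilde f$ are isospectral on $\R/\ell_1\Z$ for all $\hbar>0$.

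We finish with the two-branch argument of semiclassical inverse theory \cite{CdV,GW}. For fixed $t>0$, as $\hbar\to0$,
\[
\tr e^{-t(-\hbar^2d^2/ds^2+f)}=\frac1{\hbar\sqrt{4\pi t}}\int_0^{\ell_1}e^{-tf}\Big(1-\frac{\hbar^2t^3}{12}f'^2\Big)ds+O(\hbar^3).
\]
So the images of the measures $ds$ and $f'^2ds$ under $f$ coincide with the corresponding images for $\tilde f$. In particular $\tilde f$ is not constant and $\min\tilde f=\min f=:y_0$. For $y$ slightly larger than $y_0$, the two sums
\begin{equation}\label{two}
\sum_{f(s)=y}\frac1{|f'(s)|},\qquad\sum_{f(s)=y}|f'(s)|
\end{equation}
are unchanged when $f$ is replaced by $\tilde f$.

For $f$, each sum has two terms. Their ratio tends to $1$ as $y\downarrow y_0$, because $f-y_0$ vanishes to a finite even order at the minimum point. So the product of the two sums tends to $4$. If $\tilde f$ has $b$ global minimum points, then the same product is at least $4b^2$, by the Cauchy--Schwarz inequality. Hence $b=1$.

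The sums \eqref{two} now determine the unordered pair of values of $|f'|$ at height $y$. These values are analytic functions of $y$ on some interval $(y_0,y_0+\varepsilon)$. Therefore, after possibly replacing $\tilde f(s)$ by $\tilde f(-s)$, the increasing branches of $f$ and $\tilde f$ have the same slope at every height in this interval. The two branches are then translates of each other, and by analyticity so are $f$ and $\tilde f$. The argument for $h$ is identical.

\smallskip
Translations and reflections of either coordinate act on the rectangular torus $\R^2/\Gamma_0$. Steps 1 and 3 therefore show that $g$ is isometric to $g_0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{coro}]
Let $\bar g_s$ be the quotient metric on $\R^2/\frac12\Z^2$. Then $\Spec(g_s)$ is the union of the four spectra $\Spec_\chi(\bar g_s)$. By the min-max principle, the $j$-th element of $\Spec_\chi(\bar g_s)$ is continuous in $s$. It takes values in the discrete set $\Spec(g_0)$, so it is constant. Thus $\bar g_s$ and $\bar g_0$ have the same four spectra.

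The metrics $g_s$ and $\bar g_s$ have the same conformal factor on the universal cover, so one is Liouville if and only if the other is. Also, an isometry between the quotients lifts to these four-fold covers, which are characteristic. Both assertions now follow from Theorems \ref{main1} and \ref{main3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} V. Bangert, Mather sets for twist maps and geodesics on tori, \emph{Dynamics Reported} 1 (1988), 1--56.

\bibitem{BKT} D. B\"attig, H. Kn\"orrer and E. Trubowitz, A directional compactification of the complex Fermi surface, \emph{Compositio Math.} 79 (1991), 205--229.

\bibitem{BA} G. Ben Arous, D\'eveloppement asymptotique du noyau de la chaleur hypoelliptique hors du cut-locus, \emph{Ann. Sci. \'Ecole Norm. Sup.} 21 (1988), 307--331.

\bibitem{BF} A. V. Bolsinov and A. T. Fomenko, \emph{Integrable Hamiltonian Systems: Geometry, Topology, Classification}, Chapman \& Hall/CRC, 2004.

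\bibitem{CM} R. Cluckers and D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, \emph{Duke Math. J.} 156 (2011), 311--348.

\bibitem{CdV} Y. Colin de Verdi\`ere, A semi-classical inverse problem II: reconstruction of the potential, in \emph{Geometric Aspects of Analysis and Mechanics}, Progr. Math. 292, Birkh\"auser, 2011, 97--119.

\bibitem{DM} L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.

\bibitem{ERT} G. Eskin, J. Ralston and E. Trubowitz, On isospectral periodic potentials in $\R^n$, \emph{Comm. Pure Appl. Math.} 37 (1984), 647--676.

\bibitem{GK} C. S. Gordon and T. Kappeler, On isospectral potentials on tori, \emph{Duke Math. J.} 63 (1991), 217--233.

\bibitem{GW} V. Guillemin and Z. Wang, Semiclassical spectral invariants for Schr\"odinger operators, \emph{J. Differential Geom.} 91 (2012), 103--128.

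\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002), 553--595.

\bibitem{HKLV} J. Henheik, V. Kaloshin, Y. Li and A. Vig, Spectral rigidity of two-dimensional Liouville tori, arXiv:2511.10398.

\bibitem{HZ} H. Hezari and S. Zelditch, One can hear the shape of ellipses of small eccentricity, \emph{Ann. of Math.} 196 (2022), 1083--1134.

\bibitem{Ho71} L. H\"ormander, Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients, \emph{Comm. Pure Appl. Math.} 24 (1971), 671--704.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986), 153--201.

\bibitem{Liu} W. Liu, Fermi isospectrality for discrete periodic Schr\"odinger operators, \emph{Comm. Pure Appl. Math.} 77 (2024), 1126--1146; arXiv:2106.03726.

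\bibitem{MS} H. P. McKean and I. M. Singer, Curvature and the eigenvalues of the Laplacian, \emph{J. Differential Geom.} 1 (1967), 43--69.

\bibitem{Mo} S. A. Molchanov, Diffusion processes and Riemannian geometry, \emph{Russian Math. Surveys} 30 (1975), no. 1, 1--63.

\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set, \emph{Duke Math. J.} 133 (2006), 591--616.

\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, Microfunctions and pseudo-differential equations, Lecture Notes in Math. 287, Springer, 1973, 265--529.

\bibitem{Z} S. Zelditch, The inverse spectral problem for surfaces of revolution, \emph{J. Differential Geom.} 49 (1998), 207--264.

\end{thebibliography}

\end{document}
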